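# On higher regulators of the Siegel variety of genus four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct classes in the middle degree plus one motivic cohomology of the Siegel variety of genus four, starting from cross-ratios on the locus of decomposable abelian threefolds. Under a local condition at 2, we show that their Beilinson regulator is the product of a Fourier–Jacobi period, the value at 1 of the degree 16 Spin $L$-function, and a non-zero absolute constant. We deduce that the regulator is non-zero for infinitely many cuspidal representations of $\mathrm{GSp}_8$ whose spin Galois representation is irreducible.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Archimedean regulators. 4. Unfolding. 5. Proofs of the main theorems.

## 1. Introduction

Beilinson's conjectures [Bei] predict that a non-critical value of a motivic $L$-function is, up to a period, the regulator of classes in motivic cohomology. The first difficulty is to produce such classes. The second is to show that their regulators do not vanish.

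For the Siegel variety of genus $n$, the relevant $L$-function is the Spin $L$-function, of degree $2^n$. Lemma [Le] related it to regulators for $n=2$. Burgos Gil, Cauchi, Lemma and Rodrigues Jacinto [BCLR] did so for $n=3$, using an integral of Pollack and Shah [PoS]. In [CLR], Cauchi, Lemma and Rodrigues Jacinto built classes from modular units for almost all $n$ and wrote their regulators as adelic integrals. For $n\ge4$ they left open whether these integrals are $L$-values and whether they are non-zero. In this article we obtain both properties in genus four, for a different family of classes.

Let $G=\mathrm{GSp}_8$, whose Shimura variety has dimension 10. Throughout, $\pi=\pi_\infty\otimes\pi_f$ is a cuspidal representation of $G(\mathbf A)$ with trivial central character, and $\pi_\infty$ is the discrete series of Harish-Chandra parameter $(4,1,-2,-3)$. For a neat level $U$, a vector $\Psi\in\pi_f^U$ gives a harmonic $(5,5)$-form $\omega_\Psi$ on $\mathrm{Sh}_G(U)$. By [BCLR, CLR], this form can be paired with the image of the regulator
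$$r_{\mathcal D}:H^{11}_{\mathcal M}(\mathrm{Sh}_G(U),\overline{\mathbf Q}(6))\longrightarrow H^{11}_{\mathcal D}(\mathrm{Sh}_G(U),\mathbf R(6))\otimes\mathbf C .$$
When the rank 16 motive of $\pi$ is irreducible, Beilinson's conjectures predict one class for it, whose regulator accounts for $L(1,\pi,\mathrm{Spin})$.

Let $\tau$ be the representation of $\mathrm{PGL}_2$ attached to $\eta(2z)^{12}\in S_6(\Gamma_0(4))$, and let $\sigma$ be its residual Saito–Kurokawa lift to $\mathrm{PGSp}_4$. For $\Psi\in\pi_f$ and $\phi\in\sigma_f$ we define a Fourier–Jacobi period $\mathcal P(\Psi,\phi)$ in §4.1. It is the Gan–Gross–Prasad period corresponding to $L(\frac12,\pi\times\tau)$. We fix $\overline{\mathbf Q}$-structures on $\pi_f$ and $\sigma_f$ and call their elements algebraic.

We impose one local condition, in which $V$ is the standard representation of $G$:
$$\mathrm{Hom}_{\mathrm{Sp}_8(\mathbf Q_2)}\big(\mathcal S(V(\mathbf Q_2)^4)\otimes\pi_2,\mathbf C\big)=0.\tag{$*$}$$
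It says that $\pi_2$ has no theta lift to $\mathrm O(4,4)$. By [AG], it holds if $\pi_2$ is tempered and its standard parameter has no trivial summand, for instance if $\pi_2$ is Steinberg.

**Theorem 1.1.** *There is an absolute constant $C\in\mathbf C^\times$ with the following property. Let $\pi$ satisfy $(*)$, and let $\Psi\in\pi_f^U$ and $\phi\in\sigma_f$ be algebraic with $\mathcal P(\Psi,\phi)\ne0$. Suppose that, outside a finite set of primes $S\ni2$, the representation $\pi$ is tempered and $\Psi,\phi$ are spherical. Then $L^S(s,\pi,\mathrm{Spin})$ is meromorphic for $\mathrm{Re}\,s>\frac12$ and holomorphic at $s=1$. Moreover, there is a class $z\in H^{11}_{\mathcal M}(\mathrm{Sh}_G(U),\overline{\mathbf Q}(6))$ such that*
$$\langle r_{\mathcal D}(z),\omega_\Psi\rangle=C\cdot\mathcal P(\Psi,\phi)\cdot L^S(1,\pi,\mathrm{Spin}).$$

We say that the regulator is non-zero on $\pi$ if $\langle r_{\mathcal D}(z),\omega_\Psi\rangle\neq0$ for some $U$, $z$ and $\Psi$.

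**Theorem 1.2.**

1. *If $\pi$ is as in Theorem 1.1, the regulator is non-zero on $\pi\otimes\chi$ for all quadratic characters $\chi$, with at most 256 exceptions.*
2. *There are infinitely many $\pi$, no two of them twists of each other, on which the regulator is non-zero and whose $\mathrm{GSpin}_9$-valued Galois representation has Zariski dense image in $\mathrm{SO}_9$.*

The classes of [CLR] cannot serve here. In genus four their regulator contains an integral over $\mathrm{Sp}_4$, which vanishes under $(*)$ by Lemma 3.2. We replace modular units by elements of $H^5_{\mathcal M}(\mathcal A_3(2),\mathbf Q(3))$. Since $\mathcal A_3(2)$ has a mixed Tate motive, these realise a Klingen Eisenstein series induced from $\sigma$. We push them forward along Hecke translates of $\mathcal A_3\times\mathcal A_1\to\mathcal A_4$, so the level of $\pi$ is unrestricted.

The resulting integral is in the tradition of Kohnen–Skoruppa [KSk] and Bump–Friedberg–Ginzburg [BFG]. The integrals for $\mathrm{GSp}_8$ in [BG, BFG] need a Whittaker model, which $\pi$ does not have. To prove that $C\ne0$ we combine Sun's positivity theorem [Su] with unitary unfolding in the sense of Sakellaridis–Venkatesh [SV].

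We do not prove the whole of Beilinson's conjecture. We do not compare $C\cdot\mathcal P$ with Deligne's period, extend $z$ to an integral model, or bound the rank of motivic cohomology from above. The results we quote from [At, AG, KS] rest on Arthur's classification [Ar] and its prerequisites. Uniqueness of real Fourier–Jacobi functionals in an $L$-packet is taken from [Ch, CCZ].

## 2. Preliminaries

### 2.1. Groups

Let $e_1,\dots,e_4,f_4,\dots,f_1$ be a symplectic basis of $V$. Write $\nu$ for the similitude character, $Z_G$ for the centre, and $t_i$ for the eigenvalue of a diagonal element on $e_i$. Put
$$V_6=\langle e_2,f_2\rangle^\perp,\qquad V_4=\langle e_3,e_4,f_4,f_3\rangle,\qquad H=\mathrm{GSp}(V_6)\boxtimes\mathrm{GL}_2\subset G,$$
where $\boxtimes$ is the fibre product over $\nu$. Let $Q\subset\mathrm{GSp}(V_6)$ be the stabiliser of the line through $e_1$. Its Levi factor is $\mathrm{GL}_1\times\mathrm{GSp}(V_4)$.

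For $i\le3$, let $N_i$ be the Heisenberg group with roots $2\epsilon_i$ and $\epsilon_i\pm\epsilon_j$ for $j>i$, and let $Z_i$ be its centre. The unipotent radical of $Q$ is $N_1'=N_1\cap H$. Let $J=\mathrm{SL}_2\ltimes N_3$ be the stabiliser of $e_3$ in $\mathrm{Sp}(V_4)$, and let $\tilde J$ be generated by $J$ and the elements $d(\nu)=\mathrm{diag}(\nu,\nu,\nu,\nu,1,1,1,1)$. Set
$$R=N_1N_2J,\qquad R_H=R\cap H=N_1'Z_2J.$$
Let $\psi$ be the standard character of $\mathbf Q\backslash\mathbf A$. The character $\psi_0(u)=\psi(u_{12}+u_{23})$ of $N_1N_2$ is fixed by $\tilde J$.

We write $K(2)$ for the principal congruence subgroup of level 2 in any genus. We identify $\mathrm{Sp}_4(\mathbf F_2)$ with $\mathfrak S_6$ so that transvections are transpositions.

### 2.2. The Saito–Kurokawa representation

The form $\eta(2z)^{12}$ is positive on the imaginary axis, so $L(\frac12,\tau)>0$. The component $\tau_2$ is supercuspidal of depth zero, attached to the sign character of $\mathrm{GL}_2(\mathbf F_2)$. Let $\sigma_v$ be the Langlands quotient of the representation of $\mathrm{GSp}(V_4)$ induced from $\tau_v(A)|\det A/\nu|^{1/2}$ on the Siegel parabolic. We use the following facts.

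**(a)** The representation $\sigma=\bigotimes\sigma_v$ is spanned by residues of Siegel Eisenstein series. It is the theta lift of a cuspidal representation $\tilde\tau$ of $\mathrm{Mp}_2$ in the Waldspurger packet of $\tau$ [PS].

**(b)** The $(Z_3,\psi^{-1})$-coinvariants of $\sigma_v$ form an irreducible unitarisable representation $\rho_v$ of $J$. It is the tensor product of a Weil representation with $\tilde\tau_v$ or its dual, according to conventions [PS, GZ]. The $\psi^{-1}$-Fourier coefficient along $Z_3$ realises the quotient map $\kappa:\sigma\to\rho=\bigotimes\rho_v$ in cusp forms on $J$.

**(c)** For odd $p$, write $\tau_p=\chi_p\times\chi_p^{-1}$. Then $\sigma_p$ is induced from the unitary character $\chi_p(\det A/\nu)$ of the Siegel parabolic [RS]. Restricting to the open $J$-orbit of Lagrangians shows that $\rho_p$ is induced from $\chi_p\otimes\psi^{-1}$ on $B_{\mathrm{SL}_2}N_{\epsilon_3+\epsilon_4}Z_3$.

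**(d)** The $\mathrm U(2)$-types $(a,b)$ of the standard module of $\sigma_\infty$ satisfy $a-b\ge6$. The lowest one is $(3,-3)$, with multiplicity one. The infinitesimal character is $(3,2)$.

**(e)** The space $\sigma_2^{K(2)}$ has dimension 5 [Ro, type XIb]. It is a quotient of $\mathrm{Ind}_{\mathfrak S_2\wr\mathfrak S_3}^{\mathfrak S_6}\mathrm{sgn}_{\mathfrak S_3}=[4,1,1]\oplus[3,3]$, so it equals $[3,3]$.

### 2.3. Motivic cohomology classes

Let $X=\mathcal A_3(2)$ over $\mathbf Q$. Its cohomology is defined by taking invariants at a neat level. The group $\Gamma=\mathrm{Sp}_6(\mathbf F_2)$ acts on $X$. Put $\Sigma=\mathrm{Ind}_{Q(\mathbf F_2)}^\Gamma[3,3]$. We call the components of the image of $\mathcal A_2\times\mathcal A_1$ the product loci.

**Proposition 2.1.**

1. *The cycle class map $H^5_{\mathcal M}(X,\mathbf Q(3))\to H^5(X(\mathbf C),\mathbf Q(3))$ is onto.*
2. *The space $H^4(X(\mathbf C),\mathbf C)$ is spanned by $F^3$ and the classes of the product loci.*
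3. *We have $\dim\mathrm{Hom}_\Gamma(\Sigma,H^5(X(\mathbf C),\mathbf C))\le1$.*

*Proof.* The coarse space of $X$ is stratified by the locus $\mathcal Q$ of Jacobians of plane quartics and by copies of $\mathcal M_{0,8}$, $\mathcal M_{0,6}\times\mathcal M_{0,4}$ and $\mathcal M_{0,4}^3$. The stratum $\mathcal Q$ is the moduli space of seven ordered points in general position in $\mathbf P^2$, an open subset of affine 6-space [DO].

Marking a flex gives a finite flat cover of $\mathcal Q$. By Looijenga [Lo] (see also [Ber]), this cover is stratified by the projectivised complement of the $E_7$ reflection arrangement and by copies of that of $E_6$. The identifications come from restricting line bundles on a del Pezzo surface to an anticanonical curve, so they are defined over $\mathbf Q$. Hence $X$ has a mixed Tate motive over $\mathbf Q$. Since $\mathrm{Ext}^2$ vanishes for such motives [DG], every class in the lowest weight pieces $W_4H^4$ and $W_6H^5$ is motivic.

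The stratification shows that $\mathrm{CH}^2(X)_{\mathbf Q}$ is spanned by the product loci. As $H^4$ is of Tate type, $H^4_{\mathbf C}=W_4\oplus F^3$. This proves (2).

For (1) it suffices to show that $H^5$ has weights at most 7. Work at a neat level and filter by the strata $\mathcal A_{3-r}$ of the Satake compactification. By [BW], $H^5$ is built from subquotients of
$$H^c_c\big(\mathcal A_{3-r},H^a(\Gamma_r,H^b(\mathfrak n_r))\big),\qquad a+b+c=5,$$
where $\Gamma_r\subset\mathrm{GL}_r(\mathbf Z)$ is arithmetic and $\mathfrak n_r$ is the nilradical of the corresponding maximal parabolic. A Kostant constituent whose inversion set contains $b'$ roots of the centre of $\mathfrak n_r$ has weight $b+b'$. It therefore contributes weights at most $5-a+b'$, and we must exclude $b'-a\ge3$.

- If $r\le1$, then $b'\le1$.
- If $r=2$ and $b'=3$, the inversion set also contains one of $\epsilon_i\pm\epsilon_3$ for each $i=1,2$. Then $b=5$ and $c=0$, and $H_c^0(\mathcal A_1,\cdot)=0$.
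- If $r=3$, then $c=0$ and $b'=b$, so $a\le1$ and $b\in\{4,5\}$. The constituent is a non-trivial irreducible representation of $\mathrm{SL}_3$, and its $H^0$ and $H^1$ vanish by Borel density and Raghunathan's theorem.

For (3), note that an arrangement complement over $\mathbf Q$ has $H^{2j-1}_{\mathcal M}(\cdot,\mathbf Q(j))=0$ for $j\ge2$. By localisation, every class in $H^5_{\mathcal M}(X,\mathbf Q(3))$ is therefore a sum $\sum(Z,u_Z)$ with total divisor zero, where $Z$ is a product locus and $u_Z$ is a unit on its open stratum. Modulo constants these units are generated by cross-ratios and form the module
$$\mathcal U=\mathrm{Ind}_{\mathfrak S_6\times\mathfrak S_3}^\Gamma\big([4,2]\otimes1\ \oplus\ 1\otimes[2,1]\big).$$
By (1), $H^5$ is a quotient of the kernel of $\mathrm{div}:\mathcal U\to\mathbf Q[\Gamma/(\mathfrak S_3\wr\mathfrak S_3)]$.

We compute $\mathrm{Hom}_\Gamma(\Sigma,\mathcal U)$ by Mackey's formula. There are three orbits of $\mathfrak S_6\times\mathfrak S_3$ on non-zero vectors $v\in\mathbf F_2^4\oplus\mathbf F_2^2$.

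- If $v\in\mathbf F_2^2$, the stabiliser acts on $v^\perp/v$ through $\mathfrak S_6$. The contribution is 0.
- If $v\in\mathbf F_2^4$, the stabiliser $(\mathfrak S_2\times\mathfrak S_4)\times\mathfrak S_3$ acts through $\mathfrak S_3\times\mathfrak S_3$. On this group $[3,3]=1\otimes1\oplus[2,1]\otimes[2,1]$. The contribution is $\dim[4,2]^{\mathfrak S_2\times\mathfrak S_4}=1$.
- Otherwise the stabiliser is $(\mathfrak S_2\times\mathfrak S_4)\times\mathfrak S_2$, and both factors $\mathfrak S_2$ act on $v^\perp/v$ by the same transposition. The invariants of this transposition are $[3,1]$ in $[3,3]$ and $[4]\oplus[3,1]\oplus[2,2]$ in $[4,2]$. The contribution is 1.

So this space has dimension 2.

Quotients of even theta constants on $\mathcal A_2(2)$ show that the image of $\mathrm{div}$ contains the difference of any two threefolds $\mathcal M_{0,4}^3$ lying in one product locus. As $\mathfrak S_6\times\mathfrak S_3$ is maximal in $\Gamma$, the image contains all elements of degree zero. Finally $\Sigma^\Gamma=0$, whereas $\Sigma^{\mathfrak S_3\wr\mathfrak S_3}\ne0$, because the stabiliser of a vector with exactly two non-zero components acts through $\mathfrak S_3\times\mathfrak S_3$. Thus the image of $\mathrm{div}$ accounts for at least one of the two dimensions. ∎

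**Definition 2.2.** For $g\in G(\mathbf A_f)$, let $U_g$ be the group of elements of $H(\mathbf A_f)\cap gUg^{-1}$ whose first component lies in $K(2)$. Right translation by $g$ gives a finite map $\iota_g:\mathrm{Sh}_H(U_g)\to\mathrm{Sh}_G(U)$ of codimension 3. Let $\mathrm{pr}:\mathrm{Sh}_H(U_g)\to X$ be the projection. For $x\in H^5_{\mathcal M}(X,\overline{\mathbf Q}(3))$, put
$$\mathrm{Eis}(x,g)=\iota_{g*}\mathrm{pr}^*x\in H^{11}_{\mathcal M}(\mathrm{Sh}_G(U),\overline{\mathbf Q}(6)).$$

## 3. Archimedean regulators

### 3.1. Eisenstein series

Let $I(s)=\bigotimes I_v(s)$ be the unnormalised induction of $|t_1^2/\nu|^{s+1}\otimes\sigma$ from $Q$ to $\mathrm{GSp}_6$. It is unitary for $\mathrm{Re}\,s=\frac12$. We identify these spaces by restriction to a maximal compact subgroup, and write $E(h,f,s)$ for the Eisenstein series.

The representation $I_v(1)$ is a quotient of the standard module induced from $|\cdot|\otimes\tau_v|\det|^{1/2}$. It therefore has a unique irreducible quotient $\bar I_v$. Put
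$$I^0=\ker\big(I_2(1)\to\bar I_2\big)\otimes\bigotimes_{p>2}I_p(1),\qquad A=(I^0)^{K(2)}.$$
These spaces inherit $\overline{\mathbf Q}$-structures, and $A\subset\Sigma$ by (e).

The space $A$ generates $I^0$. At odd $p$ this holds because $\bar I_p$ is spherical. At 2 it holds because generation by $K(2)$-fixed vectors passes to induced representations and to subquotients [BD, 3.9].

**Lemma 3.1.** *The series $E(h,f,s)$ has at most a simple pole at $s=1$. Its residues span $\bigotimes\bar I_v$, which is unitary.*

*Proof.* Put $s'=2s-1$. By (a), $E$ is the residue at $w=\frac12$ of the cuspidal Eisenstein series attached to $|\cdot|^{s'}\otimes\tau|\det|^w$. The point $(s',w)=(1,\frac12)$ lies in the open positive chamber, where the local intertwining operators are holomorphic because $\tau$ is tempered. The positive roots contribute the ratios
$$\frac{\zeta(s')}{\zeta(s'+1)},\qquad\frac{L(w,\tau)\zeta(2w)}{L(w+1,\tau)\zeta(2w+1)},\qquad\frac{L(s'\pm w,\tau)}{L(s'\pm w+1,\tau)}.$$
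So the only nearby poles are simple poles along $s'=1$ and $w=\frac12$. The iterated residue is non-zero since $L(\frac12,\tau)\neq0$. Its exponents are $(-1,-\frac12)$ and $(-\frac12,-1)$, so it is square-integrable. The residues thus span a non-zero semisimple quotient of $I(1)$, which must be $\bigotimes\bar I_v$. ∎

**Lemma 3.2.** *Assume $(*)$. Then $\pi_2$ has no non-zero $\mathrm{Sp}_4$-invariant functional, and $\pi_2\otimes\bar I_2$ has no non-zero $\mathrm{Sp}_6$-invariant functional.*

*Proof.* The space $\mathrm{Sp}_8/\mathrm{Sp}_4$ is a closed orbit in $V^4$, which gives the first claim.

Similarly $\mathrm{Sp}_8\times^{\mathrm{Sp}_6}V_6^2$ is closed in $V^4$, so $\pi_2$ has no invariant pairing with $\mathcal S(V_6^2)$. It remains to see that $\bar I_2$ is a quotient of this space. Restrict functions to isotropic pairs and project to the part which is cuspidal for $\mathrm{GL}_2$. Dependent pairs do not contribute. The independent ones give a surjection onto the representation induced from $\tau_2|\det|^{1/2}\otimes1_{\mathrm{SL}_2}$. Since $|\cdot|\times\tau_2|\det|^{1/2}$ is irreducible on $\mathrm{GL}_3$, this induced representation is a quotient of the standard module. Hence it surjects onto $\bar I_2$. ∎

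### 3.2. Test vectors

Write $\mathfrak p_n=\mathfrak p_n^+\oplus\mathfrak p_n^-$ for the complexified tangent space in genus $n$. Let $\mu$ be the $\mathrm U(3)$-type $(3,0,-3)$.

By (d), every $\mathrm U(3)$-type $(a,b,c)$ of the standard module at infinity has $a-c\ge6$, and $\mu$ occurs once. So $\mu$ is its lowest type and survives in $\bar I_\infty$. It is also the only type with $a-c\ge6$ in $\bigwedge^{2,2}\mathfrak p_3=(3,1,0)\otimes(0,-1,-3)$. As $\bar I_\infty$ is unitary with the infinitesimal character of the trivial representation, it has non-zero cohomology.

**Lemma 3.3.** *There is a non-zero $\eta\in\mathrm{Hom}_{\mathrm U(3)}(\bigwedge^{2,2}\mathfrak p_3,I_\infty(s))$, independent of $s$ and with image $\mu$, such that $\partial\bar\partial\eta=0$ at $s=1$.*

*Proof.* Write a point of the Siegel space of genus 3 as $Z=\begin{pmatrix}z_1&{}^tz\\ z&Z'\end{pmatrix}$, with $z=u'+Z'u''$ and $u=(u',u'')\in\mathbf R^4$. Put $t=\det\mathrm{Im}Z/\det\mathrm{Im}Z'$. Then $\partial\bar\partial t$ is a constant multiple of $\Theta=\sum du'_i\wedge du''_i$.

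Let $V_5$ be the space of constant 2-forms in $u$ whose product with $\Theta$ is zero. It is the five-dimensional representation of $\mathrm{Sp}_4$. By (d), the only $\mathrm U(2)$-type shared by $\sigma_\infty$ and $\bigwedge^2\mathfrak p_2\otimes V_5$ is $(3,-3)=(2,-2)+(1,-1)$. It gives a cochain with values in $\sigma_\infty\otimes V_5$. This cochain is closed, since $\sigma_\infty$ is unitary and has the infinitesimal character of $V_5$.

Regard it as a closed $\sigma_\infty$-valued 4-form $\alpha$ in the variables $(Z',u)$. Both $(2,-2)$ and $(1,-1)$ have Hodge type $(1,1)$, so $\alpha$ has type $(2,2)$. The factor $\mathrm{GL}_1$ scales $t$ by $t_1^2$ and $u$ by $t_1$. Hence $t^s\alpha$ is equivariant for the representation inducing $I_\infty(s)$, and it defines $\eta$ by Frobenius reciprocity. Finally $\partial\bar\partial(t\alpha)=\partial\bar\partial t\wedge\alpha=0$. ∎

Write $\pi_\infty|_{\mathrm{Sp}_8(\mathbf R)}=\pi^1_\infty\oplus\bar\pi^1_\infty$, where $\pi_\infty^1$ has lowest $\mathrm U(4)$-type $\Lambda=(5,1,-3,-3)$. Fix a non-zero map $\omega:\bigwedge^{5,5}\mathfrak p_4\to\Lambda$ and put $\omega_\Psi=\omega\otimes\Psi$. Fix a generator $X_0$ of $\bigwedge^{14}(\mathfrak p_3\oplus\mathfrak p_1)$ and put
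$$\xi=(\omega\wedge\eta)(X_0)=\sum_iv_i\otimes\eta_i\in\Lambda\otimes\mu .$$
This vector is fixed by $\mathrm U(3)\times\mathrm U(1)$.

**Lemma 3.4.** *The vector $\xi$ is non-zero.*

*Proof.* Identify $\mathfrak p_4^+$ with quadratic forms in $y_1,\dots,y_4$. Then $\bigwedge^5\mathfrak p_4^+=(5,3,1,1)\oplus(4,4,2,0)$, and $\omega$ is the Cartan product of the first summand with the conjugate of the second.

The coefficient in $\xi$ of a suitable extreme weight vector of $\mu$ is a non-zero multiple of $\omega(a\otimes\bar b)$, where
$$a=y_1^2\wedge y_2^2\wedge y_1y_3\wedge y_3^2\wedge y_3y_4$$
and $b$ is obtained from $a$ by exchanging $y_3$ and $y_4$. The operator $y_3\partial_{y_2}$ sends $a$ to an extreme vector of $(5,3,1,1)$. Applying $y_1\partial_{y_2}$ and then $y_4\partial_{y_2}$ sends it to an extreme vector of $(4,4,2,0)$. So $a$ and $b$ have non-zero components in both summands. A Cartan product does not vanish on a non-zero pure tensor. ∎

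### 3.3. Integral expression for the pairing

We use Haar measures on finite adelic groups which give rational volumes to compact open subgroups. For $\Psi\in\pi_f$ and $f\in I_f(s)$, put
$$\mathcal I(s;\Psi,f)=\sum_i\int_{Z_G(\mathbf A)H(\mathbf Q)\backslash H(\mathbf A)}(v_i\otimes\Psi)(h)\,E(h_1,\eta_i\otimes f,s)\,dh,$$
where $h_1$ is the $\mathrm{GSp}_6$-component of $h$. Under $(*)$, Lemmas 3.1 and 3.2 show that $\mathcal I$ is holomorphic at $s=1$ for every holomorphic section. Its value there is therefore an $H(\mathbf A_f)$-invariant functional on $\pi_f\otimes I_f(1)$.

**Proposition 3.5.** *There are a constant $C_1\ne0$ and, for each algebraic $f\in A$, a class $x_f\in H^5_{\mathcal M}(X,\overline{\mathbf Q}(3))$ such that, for every $\pi$ satisfying $(*)$,*
$$\langle r_{\mathcal D}(\mathrm{Eis}(x_f,g)),\omega_\Psi\rangle=q\,C_1\,\mathcal I(1;g\Psi,f),$$
*where $q\in\mathbf Q^\times$ depends only on $U_g$.*

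*Proof.* For $f\in A$, Lemma 3.1 shows that the Eisenstein series with finite part $f$ has no pole at $s=1$, whatever its archimedean section. So $E(f)=E(\cdot,\eta\otimes f,1)$ is a $(2,2)$-form on $X$, and $\partial\bar\partial E(f)=0$ by Lemma 3.3. Its coefficients are automorphic forms, so it is slowly increasing.

We use the following facts from [BCLR] and [CLR, §3]. A real slowly increasing $(2,2)$-form $E$ with $\partial\bar\partial E=0$ defines a class $[E]=(2\partial E,E)$ in $H^5_{\mathcal D}(X,\mathbf R(3))$. Pull-back and push-forward of such classes are those of forms and of tempered currents. The pairing with $\omega_\Psi$ evaluates the second component on $\omega_\Psi$. Extending $\mathbf C$-linearly, we get
$$\langle\iota_{g*}\mathrm{pr}^*[E(f)],\omega_\Psi\rangle=q\,C_0\,\mathcal I(1;g\Psi,f)$$
for an absolute constant $C_0\ne0$ and a volume factor $q$.

The map $A\to H^5(X(\mathbf C),\mathbf C)$ sending $f$ to the class of $2\partial E(f)$ is $\Gamma$-equivariant. By Proposition 2.1(3), it becomes defined over $\overline{\mathbf Q}$ after multiplication by some $c\in\mathbf C^\times$. By Proposition 2.1(1), for algebraic $f$ there is $x_f$ whose Betti class is that of $2c\,\partial E(f)$.

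Then $r_{\mathcal D}(x_f)-c[E(f)]$ comes from $H^4(\mathbf C)/(H^4(\mathbf R(3))+F^3)$. By Proposition 2.1(2), it is a combination of regulators of constant functions on product loci. These contribute integrals of $\omega_\Psi$ over translates of $\mathcal A_2\times\mathcal A_1\times\mathcal A_1$. Each contains a period over $\mathrm{Sp}_4$ and vanishes by Lemma 3.2. Take $C_1=cC_0$. ∎

## 4. Unfolding

### 4.1. Fourier–Jacobi periods

Write $[N]=N(\mathbf Q)\backslash N(\mathbf A)$. For automorphic forms $\varphi\in\pi$ and $\phi\in\sigma$, put
$$\ell(\varphi,\phi)=\int_{[J]}\int_{[N_1N_2]}\varphi(uj)\,\psi_0(u)^{-1}\,\kappa(\phi)(j)\,du\,dj .$$

A local Fourier–Jacobi functional is an element of $\mathrm{Hom}_R(\pi_v\otimes\rho_v,\psi_0)$, continuous if $v=\infty$. We view it on $\pi_v\otimes\sigma_v$ through $\kappa$. If $\pi_v$ is tempered, its restriction to $\mathrm{Sp}_8$ is a multiplicity-free sum of members of one $L$-packet. The local Gan–Gross–Prasad theorem says that the total multiplicity in a tempered Vogan packet is one ([At] for finite $v$, [Ch, CCZ] for $v=\infty$). Hence
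$$\dim\mathrm{Hom}_R(\pi_v\otimes\rho_v,\psi_0)\le1.\tag{4.1}$$

For $v=\infty$ we shall see in §4.4 that equality holds. Fix a generator $\ell_\infty$ once and for all, and define $\mathcal P$ on $\pi_f\otimes\sigma_f$ by
$$\ell(v\otimes\Psi,w\otimes\phi)=\ell_\infty(v,w)\,\mathcal P(\Psi,\phi).$$

**Proposition 4.1.** *For $\varphi\in\pi$, $f\in I(s)$ and $\mathrm{Re}\,s\gg0$,*
$$\int_{Z_G(\mathbf A)H(\mathbf Q)\backslash H(\mathbf A)}\varphi(h)E(h_1,f,s)\,dh=\int_{Z_G(\mathbf A)R_H(\mathbf A)\backslash H(\mathbf A)}\ell(h\varphi,f(h_1))\,dh .$$

*Proof.* Unfold the Eisenstein series and integrate over $[N_1']$. Expand along $N_1/N_1'\simeq\mathbf G_a^2$. The constant term vanishes by cuspidality. The rational points of the Levi factor of $Q\boxtimes\mathrm{GL}_2$ permute the other characters transitively. The stabiliser of $\psi(u_{12})$ consists of the elements whose $\mathrm{GL}_2$-component is upper triangular with $t_2=t_1$.

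Now integrate over $[Z_2]$ and expand along $N_2/Z_2\simeq\mathbf G_a^4$. The constant term vanishes by cuspidality along the stabiliser of $\langle e_1,e_2\rangle$. The group $\mathrm{GSp}(V_4)(\mathbf Q)$ permutes the other characters transitively, and the stabiliser of $\psi(u_{23})$ is $Z_G\tilde J$. We have reached the $\psi_0$-coefficient of $\varphi$.

Finally expand along $Z_3$. Expand the constant term further, first along $N_3/Z_3$ and then along the root $2\epsilon_4$. Each resulting term either vanishes by cuspidality or is a Whittaker coefficient. The latter vanish too: the chamber of $(4,1,-2,-3)$ has a compact simple root, so $\pi_\infty$ is not generic. The non-trivial characters of $[Z_3]$ are permuted simply transitively by $d(\mathbf Q^\times)$. Collapsing this sum and integrating over $[J]$ gives the formula.

The coefficients involved are bounded and rapidly decreasing in $t_1/t_2$, $t_2/t_3$ and $t_3^2/\nu$, and $t_1^2/\nu$ is a product of positive powers of these. This gives the usual absolute convergence for $\mathrm{Re}\,s\gg0$. ∎

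For a local functional $\ell$, let $\mathcal Z_v(s;u\otimes f)$ denote the integral of $\ell(hu,f(h_1))$ over $(Z_GR_H\backslash H)(\mathbf Q_v)$.

### 4.2. Unramified places

**Proposition 4.2.** *Let $p$ be odd and $\pi_p$ unramified and tempered. Let $v_0,w_0,f_0$ be spherical vectors with $f_0(1)=w_0$ and $\ell(v_0,w_0)=1$. Then*
$$\mathcal Z_p(s;v_0\otimes f_0)=\frac{L(s,\pi_p,\mathrm{Spin})}{\zeta_p(2s)\,L(2s+\frac12,\tau_p)}.$$

*Proof.* Let $\mathsf P=\mathbf Z^4\cup(\frac12+\mathbf Z)^4$ be the cocharacter lattice of $\mathrm{PGSp}_8$, which is the weight lattice of $\mathrm{Spin}_9$. Let $W$ be the Weyl group and $\rho_0=(\frac72,\frac52,\frac32,\frac12)$. For $F\in\mathbf C[\mathsf P]$, let $[F]$ be the value at the Satake parameter of $\pi_p$ of
$$\sum_{w\in W}\mathrm{sgn}(w)\,w(x^{\rho_0}F)\Big/\sum_{w\in W}\mathrm{sgn}(w)\,x^{w\rho_0}.$$
Put $a=\chi_p(p)$ and $P(z)=(1-ap^{-1/2}z)(1-a^{-1}p^{-1/2}z)$.

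*Step 1: the Whittaker–Shintani function.* We claim that for dominant $m\in\mathsf P$,
$$\ell(p^mv_0,w_0)=p^{-4m_1-3m_2-2m_3-m_4}\Big[x^m\,\frac{1-p^{-1}x_4^{-1}}{1+p^{-1}}\prod_{i\le3}P(x_i^{-1})\Big].\tag{4.2}$$
For $m\in\mathbf Z^4$ this is Shen's formula [Sh] for $\mathrm{Sp}_8$ and the Jacobi group of degree one, with trivial Jacobi argument, after summing over the Weyl group of $\mathrm{SL}_2$.

To extend it, note that $\ell(\cdot,w_0)$ is invariant under the integral points of the upper unipotent group. So we may replace $p^mv_0$ by its Iwahori average $\delta^{1/2}(p^m)\theta_mv_0$, where $\theta_m$ is Bernstein's element. After division by $\delta^{1/2}$, both sides of (4.2) thus extend to $\mathbf C[\mathsf P]^W$-linear forms on $\mathbf C[\mathsf P]$ which agree on $\mathbf C[\mathbf Z^4]$. They agree everywhere if some invariant supported on $(\frac12+\mathbf Z)^4$ is non-zero at $\pi_p$. Otherwise $\pi_p$ is isomorphic to its unramified quadratic twist, by an isomorphism fixing $v_0$. By (4.1) this isomorphism preserves $\ell$, and both sides vanish for half-integral $m$.

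*Step 2: the Maass relation.* Let $h\in\frac12\mathbf Z$, and let $y$ be a vertex of the tree of $\mathrm{SL}_2$ whose distance from the origin has the parity of $2h$. Let $w(h,y)$ be the translate of $w_0$ by an element of $\mathrm{PGSp}_4$ which acts by $p^{h}$ on $e_3$ and by $p^{-h}$ on $f_3$, and which moves the origin of the tree to $y$. For $y$ of the opposite parity,
$$\sum_{y'\sim y}w(h,y')=w(h-\tfrac12,y)+\sum_{z\in Z_3(p^{2h}\mathbf Z_p/p^{2h+1}\mathbf Z_p)}z\,w(h+\tfrac12,y).$$
Indeed, both sides are fixed by a paramodular group (compare the level raising operators of [RS]). That group is transitive on Lagrangians, so it suffices to evaluate at the identity in the model (c). There the torus element $p^{(h,j)}$ acts by $\beta^{h+j}$, with $\beta=ap^{-3/2}$. Both sides give $p\beta^{h+j+1/2}+\beta^{h+j-1/2}$, where $j$ is the Iwasawa coordinate of $y$.

Apply $\kappa$ and use $\kappa w(-\frac12,y)=0$. We get the usual recursion for the Hecke operators $T(p^{2h})$, so that for $h\ge0$
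$$\kappa w(h,y)=p^{-2h}\sum_{y'}\kappa w(0,y'),$$
where $y'$ runs over the vertices at distance $2j\le2h$ from $y$ with $j\equiv h \pmod 1$.

*Step 3: summation.* The double cosets in $\mathcal Z_p$ are indexed by triples $(m_1,m_2,h)$ of congruent half-integers. They contribute only if $m_1\ge m_2\ge h\ge0$. Such a coset has volume $p^{6m_1+2m_2+4h}$, and the section contributes $p^{-2m_1(s+1)}$.

For $j>0$ there are $p^{2j}(1+p^{-1})$ vertices at distance $2j$. By (4.2), the sum over $j$ therefore telescopes to $p^hx_4^h$ inside the bracket. With $T=p^{-s}$ we find
$$\mathcal Z_p=\sum_{m_1\ge m_2\ge h\ge0}T^{2m_1}p^{h-m_2}\Big[x_1^{m_1}x_2^{m_2}(x_3x_4)^h\prod_{i\le3}P(x_i^{-1})\Big].$$

By antisymmetry, $(x_3x_4)^hP(x_3^{-1})$ may be replaced by $(x_3x_4)^h-p^{-1}(x_3x_4)^{h-1}$. The sum over $h$ then telescopes to $(x_3x_4)^{m_2}$, since the boundary terms $(x_3x_4)^{-1}$ and $(x_3x_4)^{-1/2}$ are singular. The non-constant terms of $P(x_2^{-1})$ are now singular as well. So are the monomials $x_1^{m_2-k}(x_2x_3x_4)^{m_2}$ for $k=1,2$. Hence
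$$\mathcal Z_p=P(T^2)\sum_{m_1\ge m_2\ge0}T^{2m_1}\big[x_1^{m_1}(x_2x_3x_4)^{m_2}\big].$$
The harmonic polynomials of degree $2m_1$ on the spin representation of $\mathrm{Spin}_9$ are the sum of the representations $(m_1,m_2,m_2,m_2)$ with $m_2\le m_1$ [Br, BG]. So the last sum equals $(1-T^2)L(s,\pi_p,\mathrm{Spin})$. ∎

### 4.3. Ramified places

**Lemma 4.3.** *Let $v\in\pi_p$ and $w\in\sigma_p$ be algebraic. There are algebraic $v'\in\pi_p$ and $f'\in I_p(1)$ such that $\mathcal Z_p(s;v'\otimes f')=\ell(v,w)$ for every local functional $\ell$ and every $s$.*

*Proof.* Convolving $v$ with a Schwartz function on $Z_3$ multiplies $\ell(d(\nu)v,\cdot)$ by its Fourier transform at $\nu$. We can thus confine $\nu$ to a small subgroup fixing $v$ and $w$.

Next convolve along $N_2$, and then along $N_1$. Each convolution multiplies the integrand by a function on the orbit of characters used in Proposition 4.1. Choose it to be the characteristic function of the orbit of the base character under a compact open group fixing the vectors already chosen. Finally take $f'$ supported on $Q$ times a small compact open group, on which it equals $w$.

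The integral is then a positive rational multiple of $\ell(v,w)$, and we rescale. All these operations are finite sums with algebraic coefficients. ∎

### 4.4. The archimedean place

We use the following consequence of Plancherel's theorem, valid over any local field. Let a group $D$ act on a vector group $N$, transitively on its non-trivial characters. Let $D_\chi$ be the stabiliser of one such character $\chi$, and let $\theta$ be a unitary representation of $D$. Integration over $D_\chi\backslash D$ is the Fourier transform on $N$, and gives a unitary isomorphism
$$\mathrm{Ind}_{ND_\chi}^{ND}(\chi\otimes\theta)\simeq\mathrm{Ind}_D^{ND}\theta.\tag{4.3}$$

For any place $v$, let $\mathcal X_v$ be the unitary induction of $\psi_0\otimes\bar\rho_v$ from $R(\mathbf Q_v)$ to $\mathrm{PGSp}_8(\mathbf Q_v)$.

**Proposition 4.4.** *The representation $\pi_\infty$ embeds in $\mathcal X_\infty$. The integral $\mathcal Z_\infty(s;\xi)$ converges for $\mathrm{Re}\,s\ge\frac12$, and $\mathcal Z_\infty(1;\xi)\neq0$.*

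*Proof.* We work with real points modulo $Z_G$ and drop the index $\infty$.

*Step 1: unitary unfolding.* The representation $\sigma$ has no $Z_3$-fixed vectors. By Mackey theory its restriction to $\tilde J$ is induced from $J$, and by (b) the inducing representation is $\rho$. Thus $w\mapsto(\nu\mapsto\kappa(d(\nu)w))$ identifies $\sigma$ with $L^2(\mathbf R^\times,\rho)$.

Let $\mathrm{Re}\,s=\frac12$ and $\mathcal Y_s=\mathrm{Ind}_H^GI(s)^\vee$. Apply (4.3) to $N_1/N_1'$ and then to $N_2/Z_2$, with the stabilisers found in Proposition 4.1. Then use the description of $\sigma|_{\tilde J}$. This gives a unitary isomorphism $\mathcal F_s:\mathcal X\to\mathcal Y_s$. Up to a scalar, on functions compactly supported modulo $R$ it is
$$\langle\mathcal F_sW(g),f\rangle=\int_{R_H\backslash H}\langle W(hg),\kappa f(h_1)\rangle\,dh.\tag{4.4}$$

*Step 2: positivity.* For $K$-finite $\zeta\in\pi\otimes I(s)$, put
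$$M_s(\zeta)=\int_H\langle h\zeta,\xi\rangle\,dh,$$
using on $I(s)$ the inner product of the compact picture.

For $\frac12\le\mathrm{Re}\,s\le1$, the coefficients of $I(s)$ are bounded by the spherical function of parameter $(1,\frac12,\frac12)$. On the line $\mathrm{Re}\,s=\frac12$, the parameter $(\frac12,\frac12,0)$ suffices. Multiplying by the Haar density of $\mathrm{Sp}_6\times\mathrm{SL}_2$ gives the growth exponents
$$(4,\tfrac52,\tfrac32;2)\quad\text{and}\quad(\tfrac72,\tfrac52,1;2).$$
After sorting, their partial sums are $(4,\frac{13}2,\frac{17}2,10)$ and $(\frac72,6,8,9)$. Harish-Chandra's function $\Xi_G$ decays with exponent $(4,3,2,1)$, whose partial sums are $(4,7,9,10)$.

The coefficients of the discrete series $\pi$ are $O(\Xi_G^{1+\varepsilon})$. So $M_s$ is continuous on the closed strip and holomorphic inside it. On the line $\mathrm{Re}\,s=\frac12$, the coefficients of $I(s)$ are even integrable against $\Xi_G$.

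Sun's theorem [Su] concerns an irreducible unitary representation with non-zero cohomology. It says that the compression of $\exp Y$ to the lowest $K$-type is positive definite for every real $Y\in\mathfrak p$. Apply it to $\pi^1$ and to $\bar I$, noting that $I(1)$ and $\bar I$ have the same compression to $\mu$. The vector $\xi$ is non-zero and fixed by $\mathrm U(3)\times\mathrm U(1)$. Hence the integrand of $M_1(\xi)$ is positive on the identity component of $H$. It vanishes on the other component, which exchanges $\pi^1$ and $\bar\pi^1$. Thus
$$M_1(\xi)>0 .$$

*Step 3: the embedding.* Let $\mathrm{Re}\,s=\frac12$ and let $f'\in I(s)^\vee$ be $K$-finite. For $\varphi\in C_c^\infty(G)$, the function $g\mapsto\int_H\varphi(hg)h^{-1}f'\,dh$ lies in $\mathcal Y_s$. Its squared norm is
$$\int_H(\varphi*\varphi^*)(h)\langle h^{-1}f',f'\rangle\,dh.$$
By Step 2, this construction extends continuously to the Harish-Chandra Schwartz space. Apply it to coefficients of $\pi$. We find that $M_s$ is obtained from a $G$-map $\pi\to\mathcal Y_s$ by evaluation at the identity.

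Since $M_1\neq0$, this map is non-zero for some $s$ on the line. By Step 1 we get an embedding $v\mapsto W_v$ of $\pi$ in $\mathcal X$. On smooth vectors, $\langle W_v(1),\kappa w\rangle$ is a non-zero Fourier–Jacobi functional. By (4.1) we may assume that it is $\ell_\infty$. It also follows that $\mathrm{Hom}_G(\pi,\mathcal Y_s)$ has dimension one for every $s$ on the line.

*Step 4: convergence.* Use the Iwasawa coordinates $t=\mathrm{diag}(t_1,t_2,t_3,1,1,t_3^{-1},t_2^{-1},t_1^{-1})$, and put $a=t_1/t_2$, $b=t_2/t_3$, $c=t_3$. The function $W^\circ_v=t_1^{-4}t_2^{-3}t_3^{-2}W_v(tk)$ is square-integrable together with all its derivatives. Applying root vectors shows that it remains so after multiplication by positive powers of $a$, $b$ and $c$. By Sobolev's lemma, its weighted $L^2$-norms in $c$ are bounded and rapidly decreasing in $a$ and $b$. These bounds are uniform in $k$ and continuous in $v$.

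The integrand of $\mathcal Z(s;v\otimes f)$ is at most
$$\|W_v^\circ\|\cdot\|\kappa(\sigma(t_3)f(k))\|\cdot\big|a^{2s}b^{2s+1}c^{2s-1}\big| .$$
The middle factor is square-integrable in $c$ by Step 1. So the integral converges absolutely for $\mathrm{Re}\,s\ge\frac12$. It is continuous in $(s,v,f)$ and holomorphic for $\mathrm{Re}\,s>\frac12$. By dominated convergence, (4.4) holds for $W_v$.

The functional $\mathcal Z(1;\cdot)$ is non-zero. Otherwise, by shrinking the support of $f$, the integral over $R_H\backslash(Q\boxtimes\mathrm{GL}_2)$ would vanish for all vectors. Translating $v$ by $N_1$ and using injectivity of the Fourier transform, so would the integral over the stabiliser of $\psi(u_{12})$. Repeating this with $N_2$ and $Z_3$ would give $\ell_\infty=0$.

*Step 5: comparison.* On the line $\mathrm{Re}\,s=\frac12$, both $M_s$ and $\mathcal Z(s;\cdot)$ come from the one-dimensional space $\mathrm{Hom}_G(\pi,\mathcal Y_s)$. Hence
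$$M_s(\zeta)\,\mathcal Z(s;\xi)=M_s(\xi)\,\mathcal Z(s;\zeta)$$
on that line. By the reflection principle, this holds on the closed strip. Take $s=1$ and a $K$-finite $\zeta$ with $\mathcal Z(1;\zeta)\neq0$. The right side is non-zero, so $\mathcal Z(1;\xi)\ne0$. ∎

## 5. Proofs of the main theorems

### 5.1. The regulator formula

*Proof of Theorem 1.1.* By (4.1) and $\mathcal P(\Psi,\phi)\ne0$, the functional $\ell$ factors at the primes outside $S$, and its local factors are non-zero on spherical vectors. Propositions 4.1 and 4.2 and Lemma 4.3 give an algebraic element $b\in\pi_f\otimes I_f(1)$ with
$$\mathcal I(s;b)=\mathcal P(\Psi,\phi)\,\mathcal Z_\infty(s;\xi)\,\frac{L^S(s,\pi,\mathrm{Spin})}{\zeta^S(2s)\,L^S(2s+\frac12,\tau)}.$$
The left side is meromorphic, and holomorphic at $s=1$. Proposition 4.4 now gives the analytic statements.

By Lemma 3.2, $\pi_f\otimes I^0$ surjects onto the $H(\mathbf A_f)$-coinvariants of $\pi_f\otimes I_f(1)$, and this remains true over $\overline{\mathbf Q}$. Moreover $A$ generates $I^0$, and $\Psi$ generates $\pi_f$. Hence
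$$\mathcal I(1;b)=\sum_j\mathcal I(1;g_j\Psi,f_j)$$
for finitely many $g_j\in G(\mathbf A_f)$ and algebraic $f_j\in A$.

The Euler factors of $\zeta(2)L(\frac52,\tau)$ at the primes in $S$ are non-zero algebraic numbers. By Proposition 3.5, a $\overline{\mathbf Q}$-linear combination $z$ of the classes $\mathrm{Eis}(x_{f_j},g_j)$ satisfies the required formula, with
$$C=\frac{C_1\,\mathcal Z_\infty(1;\xi)}{\zeta(2)\,L(\frac52,\tau)}\neq0 .\qquad∎$$

### 5.2. Non-vanishing

*Proof of Theorem 1.2(1).* The hypotheses are preserved by quadratic twists. So it suffices to bound the number $N$ of distinct quadratic characters $\chi_j$ for which the partial $L$-function of $\pi\otimes\chi_j$ vanishes at 1.

Let $a_p$ be the trace of the Satake parameter on the spin representation, so that $|a_p|\le16$ for $p\notin S$. Put $\lambda=\log\frac1{s-1}$ and $b_p=\sum_j\chi_j(p)$. As $s\to1^+$,
$$\mathrm{Re}\sum_pa_pb_pp^{-s}\le-N\lambda+O(1),\qquad\sum_pb_p^2p^{-s}=N\lambda+O(1).$$
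The Cauchy–Schwarz inequality gives $N\le16\sqrt N$, that is $N\le256$. ∎

**Lemma 5.1.** *For odd $p$, the support of $\mathcal X_p$ contains every generic tempered representation. The representation $\mathcal X_2$ contains a supercuspidal representation satisfying $(*)$.*

*Proof.* Let $p$ be odd. By (c), $\mathcal X_p$ is induced from a unitary character of $T_4N^\flat$. Here $T_4$ is the diagonal torus of $\mathrm{SL}_2\subset J$. The group $N^\flat$ is generated by all positive roots except $\epsilon_3-\epsilon_4$, and carries the character $\psi(u_{12}+u_{23}+u_{36})$.

By the Stone–von Neumann theorem we may exchange the root $\epsilon_2-\epsilon_4$ for $\epsilon_4-\epsilon_3$, and then $\epsilon_1-\epsilon_4$ for $\epsilon_4-\epsilon_2$. This yields the maximal unipotent group for the ordering $\epsilon_4>\epsilon_1>\epsilon_2>\epsilon_3$, without its simple root $\epsilon_4-\epsilon_1$. Apply (4.3) to this root group and $D=T_4$. It identifies $\mathcal X_p$ with the Whittaker space $L^2(N,\psi\backslash\mathrm{PGSp}_8)$, whose support contains all generic tempered representations [SV, §6.3].

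Let $p=2$, and let $\tau'$ be the parameter of the metaplectic factor of $\rho_2$. It is a quadratic twist of $\tau_2$. Let $\varphi$ be a tempered parameter of $\mathrm{Sp}_8$. By [At], some member of its packet has a Fourier–Jacobi functional against $\rho_2$ exactly when the sign $\varepsilon(\varphi\otimes\tau')\varepsilon(\tau')$ takes a value determined by $\rho_2$.

Take $\varphi=\chi\oplus\varphi_1\oplus\dots\oplus\varphi_4$, where the $\varphi_i$ are distinct, highly ramified, irreducible orthogonal representations of dimension two and $\chi=\prod\det\varphi_i\ne1$. Then $\varepsilon(\varphi_i\otimes\tau')=\det\varphi_i(-1)$, so the sign equals $\chi(-1)\varepsilon(\tau'\otimes\chi)\varepsilon(\tau')$. It is $+1$ for the unramified $\chi\neq1$, since then $\tau'\otimes\chi\simeq\tau'$. It is $-1$ for some $\chi$, since $\tau'$ is square-integrable [Wa]. So the required sign can be attained.

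The representation $\varphi_1$ comes from a character of a norm one torus. By choosing the value of that character at $-1$, we can also arrange $\varepsilon(\varphi)=1$, so that the packet has trivial central character. We obtain a supercuspidal representation of $\mathrm{PGSp}_8(\mathbf Q_2)$ with a Fourier–Jacobi functional, and it satisfies $(*)$ by [AG]. It is a quotient of the compact induction of $\psi_0\otimes\bar\rho_2$. Being projective, it is also a subrepresentation. ∎

*Proof of Theorem 1.2(2).* We use the Burger–Sarnak method, as in [SV, §16]. Write $\bar G=\mathrm{PGSp}_8$ and $S_0=\{\infty,2,3,5\}$. Let $\pi^0$ be the representation of $\bar G_{S_0}$ with the following components:

- at $\infty$, the discrete series $\pi_\infty$;
- at 2, the supercuspidal representation of Lemma 5.1;
- at 3, the Steinberg representation;
- at 5, a tempered unramified representation whose parameter in $\mathrm{SO}_9$ does not lie in a principal $\mathrm{PGL}_2$.

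By Proposition 4.4 and Lemma 5.1, $\pi^0$ is in the support of $\mathcal X_{S_0}=\bigotimes_{v\in S_0}\mathcal X_v$.

Let $K_m\subset\prod_{p\notin S_0}\bar G(\mathbf Z_p)$ be the preimage of $R(\mathbf Z/7^m)$. Take $\varphi\in C_c^\infty(\bar G_{S_0})$ and a form $e\in\psi_0\otimes\bar\rho$ on $[R]$ which is spherical outside $S_0$. Put
$$P_m(g)=\mathrm{vol}(K_m)^{-1/2}\int_{[R]}\sum_{\gamma\in\bar G(\mathbf Q)}(\varphi\otimes1_{K_m})(r^{-1}\gamma g)\,e(r)\,dr .$$
The inner product of two such series is an integral over $[R]\times[R]$ of the automorphic kernel of $(\varphi_1*\varphi_2^*)\otimes1_{K_m}$. The kernel has moderate growth and $e$ is rapidly decreasing, so dominated convergence applies as $m\to\infty$. Only the terms $\gamma\in R(\mathbf Q)$ survive. They give the inner product in $\mathcal X_{S_0}$ of the vectors $g\mapsto\int_{R_{S_0}}\varphi_i(r^{-1}g)\,re\,dr$.

Such vectors span a dense subspace. Hence $\mathcal X_{S_0}$ is weakly contained in the closed invariant subspace of $L^2([\bar G])$ generated by the $P_m$. The component $\pi^0_2$ is isolated in the unitary dual, and its isotypic part in $L^2([\bar G])$ is cuspidal. We therefore get cuspidal representations $\pi^{(i)}$ with $\ell\ne0$ on $\pi^{(i)}\otimes\sigma$, with $\pi_2^{(i)}=\pi_2^0$, and with $\pi^{(i)}_{S_0}\to\pi^0$.

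The Steinberg representation is also isolated. Indeed the trivial representation is isolated by property (T), and the Iwahori–Matsumoto involution preserves unitarity [BM]. So $\pi_3^{(i)}$ is Steinberg for large $i$. The standard transfer $\Pi^{(i)}$ to $\mathrm{GL}_9$ is then cuspidal and self-dual ([Ar], [KS, §2]).

We next show that $\pi^{(i)}_\infty=\pi_\infty$ for large $i$. The representation $\Pi_\infty^{(i)}$ is induced from twists $\delta_j|\det|^{s_j}$ of discrete series of $\mathrm{GL}_1$ or $\mathrm{GL}_2$, with $|\mathrm{Re}\,s_j|\le\frac12-\frac1{82}$ by [MS]. Its infinitesimal character tends to $(4,3,\dots,-4)$. Thus each $2s_j$ approaches an integer, and the bound forces $s_j\to0$. The $\delta_j$ then have distinct infinitesimal characters, so self-duality gives $s_j=0$. For large $i$, therefore, $\pi_\infty^{(i)}$ has the infinitesimal character of the trivial representation and contains $\Lambda$. By [VZ] it equals $\pi_\infty$.

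Now $\Pi^{(i)}$ is regular algebraic, so $\pi^{(i)}$ is tempered at almost all primes [Cl]. Hence $\pi^{(i)}$ satisfies the hypotheses of Theorem 1.1. By [KS, Theorem A] it has a $\mathrm{GSpin}_9$-valued Galois representation, whose Zariski closure in $\mathrm{SO}_9$ is either the whole group or a principal $\mathrm{PGL}_2$. For large $i$ the parameter at 5 excludes the second case. By part (1), the regulator is non-zero on a quadratic twist of $\pi^{(i)}$.

Varying $\pi^0_5$ gives infinitely many standard parameters at 5, and so infinitely many classes of representations up to twist. ∎
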